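\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\noi}{\noindent}
\newcommand{\pf}{\noindent{\it Proof}. }
\newcommand{\fin}{\hfill$\square$\medskip}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\bV}{\mathbf V}
\newcommand{\bL}{\mathbf L}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\tG}{\widetilde G}
\newcommand{\hG}{\widehat G}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Hom}{\operatorname{Hom}}
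\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\pos}{\operatorname{pos}}
\newcommand{\fd}{\operatorname{fd}}

\title{On the Galois periods of Iwahori-spherical discrete series representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E/F$ be an unramified quadratic extension of non-archimedean local fields and let $\HH$ be any simply connected semisimple $F$-group that splits over $E$. We compute the integral over $\HH(F)$ of every Iwahori-bi-invariant coefficient of a discrete series representation of $\HH(E)$. The answer is a sum of explicit rank one operators, indexed by the extensions of the Langlands parameter to $F$ and weighted by adjoint $L$-values. It comes from an explicit Plancherel formula for the Iwahori-invariant functions on $\HH(F)\backslash\HH(E)$. Taking ranks gives the classification of the distinguished representations in this class, with their multiplicities.
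\end{abstract}

\tableofcontents

\section{Introduction}

Let $E/F$ be an unramified quadratic extension of non-archimedean local fields of any characteristic. The residue fields of $F$ and $E$ have $u$ and $q=u^2$ elements. Let $\HH$ be a simply connected semisimple $F$-group that splits over $E$. It need not be split, or even quasi-split, over $F$. Put $G=\HH(E)$ and $H=\HH(F)$. Fix a Galois-stable Iwahori subgroup $I$ of $G$, and let $\cH$ be its Hecke algebra, with standard basis $(T_w)_{w\in W}$.

Let $\pi$ be a discrete series representation of $G$ with $M=\pi^I\neq0$. Its periods along $H$ are recorded by the operator $\bL$ on $M$ defined by
$$
\int_H\langle\tilde m,\pi(h)m\rangle\,dh=\langle\tilde m,\bL m\rangle\qquad(m\in\pi^I,\ \tilde m\in\tilde\pi^I),
$$
where $H\cap I$ has volume $1$. For split $\HH$, Broussous \cite{Br1} identified $\bL$ with the value $\sum_wu^{-l(w)}T_w$ of Gyoja's generalized Poincar\'e series. He showed that $\Hom_H(\pi,\CC)\ne0$ exactly when $\bL\neq0$. When $\dim M=1$ he evaluated $\bL$ by Macdonald's formulas. This gave his main theorem: among these representations, only the Steinberg representation and one further representation in type $G_2$ are distinguished. As he points out, no formula for $\bL$ was available in higher dimension.

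We compute $\bL$ for every $\pi$. Let $\hG$ be the dual group of $G$, with Lie algebra $\g$, rank $n$ and $N$ positive roots. Let $n_F$ be the $F$-rank of $\HH$. Let $\hG\rtimes\langle C\rangle$, with $C$ of order two, be the $L$-group of Prasad's group $\HH^{\rm op}$ \cite{Pr}. A discrete unramified parameter of $G$ is a pair $\phi=(s,e)$, with $s\in\hG$ semisimple, $e\in\g$ nilpotent and $\Ad(s)e=qe$, which lies in no proper Levi subgroup. Its centralizer $A$ is finite. Let $\cB_e^s$ be the variety of Borel subgroups containing $s$ and $\exp e$. By \cite{KL} and \cite{Re},
\begin{equation}\label{KL}
\bV_\phi:=H^*(\cB^s_e,\CC)=\bigoplus_{\rho\in{\rm Irr}\,A}M_{\phi,\rho}\otimes\rho .
\end{equation}
The non-zero $M_{\phi,\rho}$ are, without repetition as $\phi$ runs over conjugacy classes, the modules of the Iwahori-spherical discrete series representations $\pi_{\phi,\rho}$. The extensions $\phi_t$ of $\phi$ to parameters of $\HH^{\rm op}$ form the finite $A$-set
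$$
\cX_\phi=\{t\in\hG C\ ;\ t^2=s,\ \Ad(t)e=ue\}.
$$
In \S4 we attach to each $t$ a linear form $\ell_t$ on $\bV_\phi$, given by a Lefschetz integral over the fixed locus $\cB_e^t$, and a vector $\xi_t\in\bV_\phi$. In \S3 we define an invertible element $P\in\cH$ that depends only on $\HH$. Up to a scalar it is an explicit product of factors $T_\sigma$ and $(T_\sigma-u)/(u+1)$, with $\sigma$ a simple reflection. We write $\check P$ for the reversed product and $\g_e$ for the centralizer of $e$.

\begin{theorem}\label{A} (Theorem \ref{Main}) For every discrete $\phi$ we have, on $\bV_\phi$,
$$
P\,\bL\,\check P\,T_{w_0}^{-1}=\frac{u^{-N}}{(1+u)^{n_F}(1-u)^{n-n_F}}\sum_{t\in\cX_\phi}\frac{\det(1-ut\,|\,\g_e)}{\det(1+t^{-1}\,|\,\g_e)}\ \xi_t\otimes\ell_t .
$$
\end{theorem}

Up to a sign and a power of $u$, the quotient of determinants is
$$
L(0,\Ad\phi_t\otimes\eta)/L(1,\Ad\phi_t),
$$
where $\eta$ is the quadratic character of $E/F$. On one natural vector the geometry disappears from the formula. For an unramified additive character, put
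$$
\gamma_t=|\gamma(0,\Ad\phi_t\otimes\eta)|=u^{(\dim\g-\dim\g_e)/2}\,\frac{\det(1+t^{-1}\,|\,\g_e)}{\det(1+u^{-1}t^{-1}\,|\,\g_e)} .
$$
Choose basic invariants of $\g$ that are eigenvectors of $C$. Let $d_i$ be their degrees and $\varepsilon_i=\pm1$ their eigenvalues.

\begin{theorem}\label{B} (Theorem \ref{Test}) Let $\HH$ be quasi-split, let $\pi=\pi_{\phi,1}$, and let $m\in\pi^I$ be a unit vector on which the finite Hecke algebra acts by its sign character. Then
$$
\int_H\langle\pi(h)m,m\rangle\,dh=\frac{u^{N+n}}{(u+1)^{n_F}(u-1)^{n-n_F}}\ \prod_{i=1}^n\frac{u^{d_i}-\varepsilon_i}{u^{d_i}+\varepsilon_i}\ \sum_{t\in\cX_\phi}\frac1{\gamma_t}.
$$
\end{theorem}

Keeping only the rank of $\bL$, we get the multiplicity formula predicted by Prasad \cite{Pr}. Let $A_t$ be the centralizer of $t$ in $A$. The form $\HH$ determines a character $\chi_t$ of $A_t$ (\S8), which is trivial if $\HH$ is quasi-split.

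\begin{theorem}\label{C} (Theorem \ref{Mult}) If $M_{\phi,\rho}\ne0$, then
$$
\dim\Hom_H(\pi_{\phi,\rho},\CC)={\rm rank}\,(\bL\,|\,M_{\phi,\rho})=\sum_{t\in\cX_\phi/A}\dim\Hom_{A_t}(\chi_t,\rho).
$$
\end{theorem}

All three results are read off from the discrete part of a Plancherel formula for $L^2(H\backslash G)^I$, in which every density and constant is explicit (Theorem \ref{Plancherel}).
\medskip

The distinction of the Steinberg representation is due to Broussous and Court\`es \cite{BC} and to Beuzart-Plessis \cite{BP1}. The latter also expresses discrete series multiplicities as integrals of characters. A general but non-effective distinction criterion for $\cH$-modules is given in \cite{Br2}. The closest results to ours are Beuzart-Plessis's Plancherel formulas with adjoint $\gamma$-factors, for ${\rm GL}_n(F)\backslash{\rm GL}_n(E)$ and for Hermitian matrices \cite{BP2,BP3}. They treat all representations, but only in type $A$. For functions invariant under a hyperspecial subgroup, see \cite{Sa}. The series $\bL$ also appears in Lusztig's paper \cite{Lu2}, where its rank is determined for finite Weyl groups.

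Several ideas in the proof are borrowed. The module of \S3, and the use of a tensor square with its flip, come from Lusztig and Vogan \cite{LV}. The constant term formula of \S6 is modelled on Opdam's formula for the trace of $\cH$ \cite{Op1}. Replacing iterated residues by the stratification of the nilpotent cone is an idea of Kazhdan and Okounkov \cite{KO}. The induction of \S8 follows the analysis of symmetric orbits by Richardson and Springer \cite{RS}.
\medskip

\noi{\bf Remark.} One expects similar formulas for ramified $E/F$ and for discrete series without Iwahori-fixed vectors. We prove nothing in those cases.
\medskip

After the notation of \S2, we give in \S3 generators and relations for the $I$-invariant functions on $H\backslash G$. The vectors $\xi_t$ are defined in \S4. In \S5 we expand a constant term along the nilpotent orbits, and in \S6 we identify this constant term with the scalar product on $H\backslash G$. The three theorems are proved in \S\S7--9.

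\section{Notation}

We write $\theta$ for the generator of ${\rm Gal}(E/F)$. We put $v=-u$ and fix a square root of $v$.

Let $\tG$ be the simply connected cover of $\hG$. Fix a pinning, with maximal torus $\widetilde T$, weight lattice $X$, root lattice $Q$ and Weyl group $W_0$, whose longest element is $w_0$. For a simple root $\alpha$, the reflection is $\sigma_\alpha$ and the fundamental weight is $\varpi=\varpi_\alpha$. We write $\mu\geq0$ if $\mu$ is a sum of positive roots, and $z^\lambda$ for the basis of $\CC[X]$. Let $B$ be the Borel subgroup of the {\it negative} roots, $\mathfrak b$ its Lie algebra and $\n$ the nilradical of $\mathfrak b$. The opposite nilradical $\n^+$ is identified with the dual of $\n$.

We have $W=Q\rtimes W_0\subset\widetilde W=X\rtimes W_0=W\rtimes\Omega$, where $\Omega$ consists of the elements of length $0$. Translations are written $\tau_\lambda$. We place the base alcove so that
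\begin{equation}\label{length}
l(\tau_\lambda w)=\sum_{\beta>0,\ w^{-1}\beta>0}|\langle\lambda,\beta^\vee\rangle|+\sum_{\beta>0,\ w^{-1}\beta<0}|\langle\lambda,\beta^\vee\rangle+1| .
\end{equation}
The Hecke algebras of $W_0\subset W\subset\widetilde W$ are $\cH_0\subset\cH\subset\widetilde\cH$, with $(T_\sigma+1)(T_\sigma-q)=0$. We abbreviate $T_\alpha=T_{\sigma_\alpha}$. The Bernstein subalgebra $\mathcal A\simeq\CC[X]$ has the basis $(Y^\lambda)$, with $Y^\lambda=v^{-l(\tau_\lambda)}T_{\tau_\lambda}$ for dominant $\lambda$. The element $T_\alpha$ commutes with the $\sigma_\alpha$-invariants of $\mathcal A$, and
\begin{equation}\label{Bern}
Y^{\lambda-\alpha}=qT_\alpha^{-1}Y^\lambda T_\alpha^{-1}\quad\text{if }\langle\lambda,\alpha^\vee\rangle=1 .
\end{equation}
Let $\jmath$ be the diagram automorphism $-w_0$, and let $h\mapsto\check h$ be the anti-automorphism $T_w\mapsto T_{w^{-1}}$. The anti-automorphism $h^\flat=\jmath(T_{w_0}\check hT_{w_0}^{-1})$ fixes all the $T_\alpha$ and $Y^\lambda$.

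The element $\theta$ acts on $W$ by an involution $\vartheta$ of the affine diagram. Write $\vartheta=\Ad(\omega)\circ\theta_0$, where $\theta_0$ is an automorphism of the finite diagram and $\omega\in\Omega$. Then $\theta_0^2=1$ and $\theta_0(\omega)=\omega^{-1}$. If $\HH$ is quasi-split we take a $\theta$-stable special vertex as origin, so that $\omega=1$. We put $*=\jmath\theta_0$, and $C$ acts on $\tG$ by the corresponding pinned automorphism. Let $W_0^*\subset W_0$ and $\Lambda\subset X$ be the fixed groups of $*$. Let $\Lambda^+$ be the set of dominant elements of $\Lambda$, and $n_+$ the rank of $\Lambda$. Finally put
$$
\epsilon=\frac{1-u}{1+u},\qquad\Delta=\det(1+uC\,|\,{\rm Lie}\,\widetilde T),\qquad\text{so that }\ \epsilon^{n_+}\Delta=(1-u)^n .
$$

\section{Iwahori-invariant functions on $H\backslash G$}

Let $\cM$ have a basis $(a_w)$ indexed by the twisted involutions, that is, the $w\in\widetilde W$ with $\theta_0(w)=w^{-1}$. For a simple reflection $\sigma$ with $\sigma w>w$, put
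\begin{equation}\label{LV}
T_\sigma a_w=\begin{cases}a_{\sigma w\theta_0(\sigma)}&\text{if }\sigma w\neq w\theta_0(\sigma),\\ ua_w+(u+1)a_{\sigma w}&\text{if }\sigma w=w\theta_0(\sigma).\end{cases}
\end{equation}
The quadratic relation determines the remaining values of $T_\sigma$. By \cite{LV} and \cite{Lu1}, these formulas define a module for any Coxeter system with a diagram involution. In that generality one also has (\cite{Lu2}, 1.7):
\begin{equation}\label{coeff}
\begin{array}{c}\text{the coefficient of $a_1$ in $T_xa_1$ is $u^{l(x)}$ if the involution fixes $x$,}\\ \text{and is $0$ otherwise.}\end{array}
\end{equation}
We apply this to each coset of $W$, and let $\Omega$ act by twisted conjugation. Then $\cM$ is an $\widetilde\cH$-module, and
\begin{equation}\label{add}
T_xa_w=a_{xw\theta_0(x)^{-1}}\quad\text{if }\ l(xw\theta_0(x)^{-1})=l(w)+2l(x).
\end{equation}
Let $d(w)$ be the multiplicity of $-1$ as an eigenvalue of the linear part of $w\theta_0$. Define a bilinear form $\langle\,,\rangle$ on $\cM$ by declaring the $a_w$ orthogonal, with $\langle a_w,a_w\rangle=v^{l(w)}\epsilon^{d(w)}$. By (\ref{LV}), the adjoint of $h$ is $\check h$. Let $\cM_\omega$ be the span of the $a_w$ with $w\in W\omega$. Note that $d(\omega)=n-n_F$.

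\begin{proposition}\label{Model} The $\cH$-module $C_c(H\backslash G)^I$ is isomorphic to $\cM_\omega$, the characteristic function of $HI$ corresponding to $a_\omega$. If $H\backslash HI$ has volume $1$, the integral of a product of two functions is $\langle\,,\rangle_H:=\epsilon^{n_F-n}\langle\,,\rangle$.
\end{proposition}

\pf Identify $G/I$ with the set of chambers of the building. For a chamber $D$, the element $w=\pos(D,\theta D)\omega$ is a twisted involution. If $D$ and $D'$ give the same $w$, some $g\in G$ takes $(D,\theta D)$ to $(D',\theta D')$. Then $g^{-1}\theta(g)$ is a cocycle in the stabilizer of $(D,\theta D)$. This stabilizer is the group of integral points of a smooth group scheme with connected fibres, so the cocycle is trivial by Lang's theorem. Hence $D'\in HD$.

Let $\sigma w>w$, and consider the $\sigma$-panel of $D$. In the first case of (\ref{LV}), its $q$ other chambers have invariant $\sigma w\theta_0(\sigma)$. In the second case the panel is parallel to its image under $\theta$, and $\theta$ followed by projection is a descent datum on ${\mathbb P}^1({\mathbb F}_q)$. The $u+1$ rational points have invariant $w$, and the others have invariant $\sigma w$. So every twisted involution in $W\omega$ occurs, and the characteristic functions of the orbits satisfy (\ref{LV}). (For split $\HH$ this count is due to Court\`es \cite{BC}.) The self-adjointness of the $T_\sigma$ determines the volumes of the orbits. \fin

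For $h\in\cH$, viewed as a function on $G$, we get $\Xi(h):=\int_Hh=\langle ha_\omega,a_\omega\rangle_H$. By (\ref{coeff}), $\Xi(T_w)$ is $u^{l(w)}$ if $\vartheta(w)=w$, and $0$ otherwise. A coefficient of $\pi$ takes the value $q^{-l(w)}\langle\tilde m,T_wm\rangle$ on $IwI$. Hence
\begin{equation}\label{series}
\bL=\sum_{w\in W,\ \vartheta(w)=w}u^{-l(w)}T_w .
\end{equation}
On a discrete series module the terms decrease exponentially.
\medskip

For $\mu\in\Lambda^+$ put $b_\mu=v^{-l(\tau_\mu)/2}a_{\tau_\mu w_0}$. By (\ref{add}), $Y^\lambda b_\mu=b_{\mu+\lambda+\lambda^*}$ for dominant $\lambda$. So there is a unique way to define $b_\mu$ for all $\mu\in\Lambda$ such that this holds for all $\lambda\in X$. Let $Y^\lambda$ act on $\CC[\Lambda]$ as multiplication by $z^{\lambda+\lambda^*}$. We obtain a homomorphism
$$
b\ :\ \cM':=\widetilde\cH\otimes_{\mathcal A}\CC[\Lambda]\longrightarrow\cM,\qquad h\otimes z^\mu\mapsto hb_\mu .
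$$
We abbreviate $1\otimes f$ to $f$. The longest element of $W_0\tau_\mu W_0$ is $\tau_\mu w_0$. From any twisted involution in this double coset one reaches it by steps (\ref{LV}) with $\sigma\in W_0$. Each step applies one of the invertible elements $T_\sigma$ and $(T_\sigma-u)/(u+1)$. Thus $\cM=\bigoplus_{\mu\in\Lambda^+}\cH_0b_\mu$.

Let $\mu_o\in\Lambda^+$ be such that $\omega\in W_0\tau_{\mu_o}W_0$. It is $0$ if $\HH$ is quasi-split. Choose a chain of steps from $\omega$ to $\tau_{\mu_o}w_0$, and let $P$ be $v^{-l(\tau_{\mu_o})/2}$ times the corresponding product. Then $Pa_\omega=b_{\mu_o}$.

We shall work with the symmetric form $(m,m')=\langle m,T_{w_0}^{-1}\jmath m'\rangle$, where $\jmath a_w=a_{\jmath(w)}$. For this form the adjoint of $h$ is $h^\flat$.

\begin{lemma}\label{Gram} Let $\mu,\nu\in\Lambda^+$ and $w\in W_0$. Then $(T_wb_\mu,b_\nu)=\epsilon^{n_+}v^{l(w)}$ if $\nu=\jmath\mu$, $w\in W_0^*$ and $w\mu=w_0\mu$. Otherwise it is $0$.
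\end{lemma}

\pf The quantity is $\langle T_x^{-1}b_\mu,b_{\jmath\nu}\rangle$ with $x=w^{-1}w_0$. It vanishes unless $\jmath\nu=\mu$, and $\langle b_\mu,b_\mu\rangle=v^N\epsilon^{n_+}$. Let $W_\mu\subset W_0$ be the stabilizer of $\mu$, and put $T'_\alpha=-qT_\alpha^{-1}=q-1-T_\alpha$. For $y\in W_\mu$ with $y^*=y^{-1}$, put
$$
a'_y=\sqrt{-1}^{\,l(w')+d(w')}\,|\langle a_{w'},a_{w'}\rangle|^{-1}\,a_{w'},\qquad w'=\tau_\mu yw_0 .
$$
Substitution in (\ref{LV}) shows that the $T'_\alpha$ and the $a'_y$ satisfy (\ref{LV}) for $(W_\mu,*)$. So for $x\in W_\mu$, (\ref{coeff}) says that the coefficient of $b_\mu$ in $T_x^{-1}b_\mu$ is $v^{-l(x)}$ if $x^*=x$, and $0$ otherwise.

In general write $x=x_2x_1$ with $x_2\in W_\mu$ and $x_1$ minimal in $W_\mu x$. By (\ref{add}), $T_{x_1}^{-1}$ takes each $a_{w'}$ as above to a basis vector of length $l(w')-2l(x_1)$. So the coefficient is $0$ if $x_1\neq1$. \fin

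Let $\mathcal R\subset\cM'$ be the submodule generated by the following elements, where $\alpha$ is simple and $\mu\in\Lambda$.
\begin{itemize}
\item[(R1)] If $\alpha^*=\alpha$: $T_\alpha\otimes z^{-\alpha}f-vf$. Here $f=z^\mu$ with $\langle\mu,\alpha^\vee\rangle=1$, or $f=z^\mu+z^{\mu+\alpha}$ with $\langle\mu,\alpha^\vee\rangle=0$.
\item[(R2)] If $\alpha^*$ is orthogonal to $\alpha$: $(T_\alpha-T_{\alpha^*})\otimes z^\mu$, with $\langle\mu,\alpha^\vee\rangle=0$.
\item[(R3)] If $\alpha^*$ is adjacent to $\alpha$: $\big((T_{\alpha^*}-v)T_\alpha-(T_\alpha-v)T_{\alpha^*}\big)\otimes z^\mu$, with $\langle\mu,\alpha^\vee\rangle=0$.
\end{itemize}
In each case put $J=\{\alpha,\alpha^*\}$. Let $W_J$ be the corresponding parabolic subgroup, $\cH_J$ its Hecke algebra, $\sigma_J$ its longest element, and $\delta$ the sum of the elements of $J$. The $\sigma_J$ are the simple reflections of $W_0^*$, and $\sigma_J$ acts on $\Lambda$ as the reflection in $\delta$.

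\begin{lemma}\label{Rel} We have $b(\mathcal R)=0$.
\end{lemma}

\pf Multiplying by $Y^\lambda$ with $\lambda$ orthogonal to $J$, we may assume that $\mu$ is large on the simple coroots outside $J$. In the notation of the previous proof, $T'_\alpha a'_1$ is symmetric in $\alpha,\alpha^*$ in case (R2). The same holds for $(T'_{\alpha^*}-u)T'_\alpha a'_1=(u+1)a'_{\sigma_J}$ in case (R3). These are the required relations.

Consider (R1) with $\langle\mu,\alpha^\vee\rangle=1$. Then $\langle\mu-\alpha,\beta^\vee\rangle\geq-1$ for all $\beta>0$. So (\ref{length}) and (\ref{add}) give $b_{\mu-\alpha}=v^{1-l(\tau_\mu)/2}a_{\tau_{\mu-\alpha}w_0}$, and then $T_\alpha b_{\mu-\alpha}=vb_\mu$.

Now let $\langle\mu,\alpha^\vee\rangle=0$, and put $\mu'=\mu-2\varpi+\alpha\in\Lambda^+$. For $\nu\in\{\mu,\mu'\}$ put $b'_\nu=v^{-l(\tau_\nu)/2}a_{\tau_\nu\sigma_\alpha w_0}$. By (\ref{LV}),
$$
T_\alpha b'_\nu=(1-v)b_\nu-vb'_\nu,\qquad qT_\alpha^{-1}b_\nu=vb_\nu+(q+v)b'_\nu .
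$$
The element $x=\sigma_\alpha\tau_\varpi$ has length $l(\tau_\varpi)-1$, and (\ref{add}) gives $T_xb'_{\mu'}=v^{l(x)}b'_\mu$. Thus $Y^\varpi b'_{\mu'}=v^{-1}T_\alpha b'_\mu$. Applying $T_\alpha Y^{\varpi-\alpha}=qY^\varpi T_\alpha^{-1}$ to $b_{\mu'}$, we find
$$
T_\alpha b_{\mu-\alpha}=vb_{\mu+\alpha}+(v+1)T_\alpha b'_\mu=vb_{\mu+\alpha}+(v-T_\alpha)b_\mu ,
$$
as required. \fin

\begin{lemma}\label{Span} We have $\cM'=\mathcal R+\sum_{\mu\in\Lambda^+}\cH_0\otimes z^\mu$.
\end{lemma}

\pf We work modulo $\mathcal R$. Since $\widetilde\cH=\cH_0\mathcal A$, an induction inside the convex hull of $W_0\mu$ reduces the lemma to the following claim. If $k=\langle\mu,\alpha^\vee\rangle<0$, then $z^\mu$ lies in the sum of the $\cH_Jz^\nu$ with $\nu\in\mu+{\mathbb Z}\delta$ and $\mu<\nu\leq\sigma_J\mu$.

The element $\sum_{\lambda\in W_J\varpi}Y^\lambda$ commutes with $\cH_J$. Multiplying by it, the claim for $k$ implies the claim for $k-2$ in case (R1), and for $k-1$ in the other cases. In case (R1), the values $k=-1,-2$ are given by the relations themselves.

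In the other cases let $k=-1$, and write $z^\mu=Y^{\sigma_J\varpi}z^{\nu}$ with $\nu$ orthogonal to $J$. Then $Y^\varpi z^\nu=z^{\sigma_J\mu}$, and $Y^\varpi$ commutes with $T_{\alpha^*}$. In case (R2), (\ref{Bern}) gives
$$
z^\mu=qT_\alpha^{-1}Y^\varpi T_\alpha^{-1}z^\nu=qT_\alpha^{-1}T_{\alpha^*}^{-1}z^{\sigma_J\mu}.
$$
In case (R3), (\ref{Bern}) gives $z^\mu\in\cH_JY^\varpi T'_\alpha T'_{\alpha^*}z^\nu$, and the relation reads
$$
T'_\alpha T'_{\alpha^*}z^\nu=(T'_{\alpha^*}-u)T'_\alpha z^\nu+uT'_{\alpha^*}z^\nu .
$$
Since $Y^\varpi T'_\alpha z^\nu=-T_\alpha z^{\mu+\delta}$, the claim follows. \fin

\section{Standard modules: models and period vectors}

Let $\cB=\tG/B$ and let $\cN\subset\g$ be the nilpotent cone. Let $\tilde\g$ be the variety of pairs $(x,B')$ with $x\in{\rm Lie}\,B'$, and let $\widetilde\cN\subset\tilde\g$ be defined by $x\in\n_{B'}$. The group $(\tG\rtimes\langle C\rangle)\times\CC^\times$ acts on these varieties, $y\in\CC^\times$ multiplying $x$ by $y$. Let $\cL_\lambda$ be the line bundle with fibre $\lambda$ at $B$. For $\mu\in\Lambda$ we let $C$ act trivially on the fibre of $\cL_\mu$ at $B$. In this way every $f\in\CC[\Lambda]$ is an equivariant class.

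By \cite{KL} and \cite{CG}, Chapter 7, the convolution algebra $K^{\tG\times\CC^\times}({\rm St})$ of ${\rm St}=\widetilde\cN\times_\cN\widetilde\cN$, specialized at $y=q^{-1}$, is $\widetilde\cH$. Let ${\rm St}_\alpha$ be the smooth variety of triples $(x,B',B'')$ such that $B'$ and $B''$ lie on a line of type $\alpha$ contained in the Springer fibre of $x$. We normalize the isomorphism as follows: $Y^\lambda$ is $\cL_\lambda$ on the diagonal, and $-(T_\alpha+1)$ is $\cL_{-\varpi}\boxtimes\cL_{\varpi-\alpha}$ on ${\rm St}_\alpha$. Exchanging the two factors then induces $h\mapsto h^\flat$.

On the equivariant $K$-group $\CC[X]$ of $\widetilde\cN$, an element $h$ acts by an operator $\sum_{x\in W_0}h_x\,x$ with $h_x\in\CC(\widetilde T)$. Here $Y^\lambda$ acts by $z^\lambda$, and
\begin{equation}\label{DL}
T_\alpha={\sf p}(z^\alpha)+{\sf c}(z^\alpha)\sigma_\alpha,\qquad{\sf p}(z)=\frac{(q-1)z}{z-1},\quad{\sf c}(z)=\frac{1-qz}{z-1}.
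\end{equation}

For each nilpotent orbit choose a homomorphism ${\rm SL}_2\to\tG$, with nilpotent elements $e$ and $\bar e$. Write $\varphi(a)$ for the image of ${\rm diag}(a,a^{-1})$. Let $\mathfrak r_e$ be the Lie algebra of the centralizer of ${\rm SL}_2$, and $\mathfrak u_e$ the part of $\g_e$ of positive weight, so that $\g_e=\mathfrak r_e\oplus\mathfrak u_e$. Choose a maximal compact subgroup of the centralizer of ${\rm SL}_2$ in $\tG\rtimes\langle C\rangle$, and let $R_e$ be its intersection with $\tG C$. If $R_e$ is not empty, it carries an invariant probability measure $dk$. For $k\in R_e$ put
$$
t=k\varphi(u^{1/2}),\qquad s=t^2,\qquad\dot t=(t,u^{-1}),\qquad\dot s=\dot t^{\,2}.
$$
Let $\Sigma=e+\g_{\bar e}$ be the Slodowy slice and $\widetilde\Sigma$ its inverse image in $\widetilde\cN$, which is smooth. The element $\dot t$ contracts $\Sigma$ to $e$. So the fixed loci of $\dot t$ and $\dot s$ in $\widetilde\Sigma$ are the smooth projective varieties $\cB_e^t\subset\cB_e^s$.

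For $\gamma\in\{\dot s,\dot t\}$, let $\ch_\gamma$ be the Chern character on the fixed locus, weighted by the eigenvalues of $\gamma$. Let ${\sf N}^\vee$ be the conormal bundle of the fixed locus. The {\it Lefschetz integral} of a cohomology class $x$ is
$$
{\rm Lef}_\gamma(x)=\int_{\widetilde\Sigma^\gamma}\frac{x\ {\rm Td}(\widetilde\Sigma^\gamma)}{\sum_j(-1)^j\ch_\gamma(\Lambda^j{\sf N}^\vee)} .
$$
On $\bV=H^*(\cB_e^s,\CC)$ we have the non-degenerate form $(x|x')={\rm Lef}_{\dot s}(xx')$. Restrict $h\in\widetilde\cH$ to the part of ${\rm St}$ above $\Sigma$, view the result on $\widetilde\Sigma\times\widetilde\Sigma$, and apply $\ch_{\dot s}$. This gives a tensor $\sum h'\otimes h''\in\bV\otimes\bV$, and $hx=\sum h'\,(h''|x)$ is the standard module structure (\cite{CG}, 5.11 and 8.1). The adjoint of $h$ is $h^\flat$, and the centre acts by evaluation at $s$. This is the module structure meant in (\ref{KL}). The regular orbit gives the Steinberg representation.

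Let $\psi$ be multiplication by $2^i$ on $H^{2i}$. For $f\in\CC[\Lambda]$ we define the {\it period vector} $\xi_{t,f}\in\bV$ by
\begin{equation}\label{xi}
(x\,|\,\xi_{t,f})={\rm Lef}_{\dot t}\big(\psi(x|_{\cB_e^t})\,\ch_{\dot t}(f)\big),\qquad x\in\bV .
\end{equation}
We put
$$
\xi_t=\xi_{t,z^{\mu_o}},\qquad\ell_t=(\ \cdot\ |\,\xi_{t,z^{\jmath\mu_o}}).
$$
As $\mu_o+\jmath\mu_o\in Q$, the operator $\xi_t\otimes\ell_t$ depends only on the image of $t$ in $\hG C$.

The operation $\psi$ arises as follows. Let $\Gamma$ act on a scheme ${\sf Z}$, and let $\cF$ be a complex that is equivariant for a subgroup $\Gamma^0$ of index two. For $\gamma\notin\Gamma^0$, the flip makes
$$
\Sq_{\sf Z}\cF=\cF\otimes^L_{\mathcal O_{\sf Z}}\gamma^*\cF
$$
a $\Gamma$-equivariant complex. If ${\sf Z}$ is smooth and $\gamma$ is semisimple, then
\begin{equation}\label{Adams}
\ch_\gamma(\Sq_{\sf Z}\cF)=\psi(\ch_{\gamma^2}\cF)\quad\text{on }{\sf Z}^\gamma .
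\end{equation}
To see this, resolve $\cF$ by vector bundles and split these into eigenbundles $\cF_a$ of $\gamma^2$. The off-diagonal blocks are exchanged and contribute $0$. A diagonal block contributes $a(\ch S^2\cF_a-\ch\Lambda^2\cF_a)=a\,\psi(\ch\cF_a)$, with the sign of its degree.

\section{A residue formula}

We view $\CC[\Lambda]$ as a ring of functions of $t\in\widetilde TC$, by $z^\mu(xC)=\mu(x)$. Then $\lambda(t^2)=z^{\lambda+\lambda^*}$. Put
$$
\zeta=\det(1+t\,|\,\n)\det(1+ut\,|\,\n^+),\qquad\kappa=\frac{\det(1-t^2\,|\,\n^+)}{\det(1+u^{-1}t\,|\,\n^+)\det(1-ut\,|\,\n^+)} .
$$
Define a map from $\cM'$ to rational functions by
$$
\cE(h\otimes f)=\zeta^{-1}\sum_{x\in W_0^*}h_x(t^2)\,x(\zeta f).
$$
We expand all denominators as series in the $z^\mu$ with $\mu\geq0$, and write $\CT$ for the constant term.

\begin{proposition}\label{Residue} For $h\in\widetilde\cH$ and $f,g\in\CC[\Lambda]$,
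$$
\CT\big(\kappa\,g\,\cE(h\otimes f)\big)=u^N\Delta\sum_e\int_{R_e}\frac{\det(1-t^{-1}\,|\,\mathfrak u_e)}{\det(1+ut\,|\,\g_e)}\,(h\xi_{t,f}\,|\,\xi_{t,g})\,dk ,
$$
where $e$ runs over the nilpotent orbits.
\end{proposition}

We shall compute one Euler characteristic in two ways. The complex involved is unbounded, and the next lemma controls it.

Let $\Gamma^0\subset\Gamma$ be as above, ${\sf Y}$ a smooth $\Gamma$-variety, and $U$ a $\Gamma$-module of dimension $c$. Let ${\sf Z}$ be the zero scheme of an equivariant map ${\sf Y}\to U$, and assume that it has codimension $c$. For a $\Gamma^0$-equivariant coherent sheaf $\cF$ on ${\sf Z}$, put
$$
\cF^\vee=R{\mathcal Hom}_{\sf Z}(\cF,\mathcal O_{\sf Z}),\qquad\cK=R{\mathcal Hom}_{\sf Z}(\Sq_{\sf Z}\cF,\mathcal O_{\sf Z}).
$$
The complex $\cF^\vee$ is bounded because ${\sf Z}$ is Gorenstein, and $\cK$ is bounded below. Let $U'$ be the twist of $U$ by the sign character of $\Gamma/\Gamma^0$.

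\begin{lemma}\label{Koszul} The bounded complex $\cK'=\Sq_{\sf Y}(\cF^\vee)\otimes\det U'[-c]$ has an increasing filtration with graded pieces $\cK\otimes\Lambda^jU'[-j]$, for $j=0,\dots,c$ in this order.
\end{lemma}

\pf We have
$$
\Sq_{\sf Y}\cF=(\cF\boxtimes\gamma^*\cF)\otimes^L_{\mathcal O_{{\sf Z}\times{\sf Z}}}(\mathcal O_{\sf Z}\otimes^L_{\mathcal O_{\sf Y}}\mathcal O_{\sf Z}).
$$
The Koszul complex shows that the last factor has homology $\mathcal O_{\sf Z}\otimes\Lambda^jU^\vee$ in degree $j$, the flip acting by $(-1)^j$. Its truncations filter $\Sq_{\sf Y}\cF$ with pieces $\Sq_{\sf Z}\cF\otimes\Lambda^j(U')^\vee[j]$, the piece $j=0$ being a quotient. Now apply $R{\mathcal Hom}_{\sf Y}(-,\mathcal O_{\sf Y})$. This functor commutes with $\Sq_{\sf Y}$, and on complexes over ${\sf Z}$ it equals $R{\mathcal Hom}_{\sf Z}(-,\mathcal O_{\sf Z})\otimes\det U[-c]$. \fin

We use the lemma in the following way. Fix a cocharacter that commutes with $\gamma$ and has positive weights on $U$. Call a representation {\it admissible} if its weight spaces are finite-dimensional and its weights are bounded below. Let $\Psi$ be an exact functor to complexes of representations, commuting with tensor products by $\Gamma$-modules. Suppose that $\Psi\cK$ is bounded below, and that $\Psi\cK'$ is bounded with admissible cohomology.

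By the lemma, $H^i\Psi\cK$ is built from subquotients of $H^i\Psi\cK'$ and of the $H^{i-1-j}\Psi\cK\otimes\Lambda^jU'$ with $j\geq1$. By induction it is admissible, and its lowest weight tends to infinity with $i$. So $\bigoplus_iH^i\Psi\cK$ is admissible, and the graded alternating traces satisfy
\begin{equation}\label{trace}
\tr(\gamma,\Psi\cK)=\frac{\tr(\gamma,\Psi\Sq_{\sf Y}\cF^\vee)}{\det(1+\gamma\,|\,U^\vee)},
\end{equation}
the quotient being expanded in increasing weights.
\medskip

\noi{\it Proof of Proposition \ref{Residue}}. The scheme $Z=\tilde\g\times_\g\tilde\g$ has dimension $\dim\g$, so it is a local complete intersection. By linearity and biduality we may assume that $f=z^\mu$, $g=z^\nu$, and that $h$ is the class of $\cF^\vee$, where $\cF$ is a $\tG\times\CC^\times$-equivariant coherent sheaf on ${\rm St}\subset Z$. Form $\cK$ on $Z$, put $\cL=\cL_\nu\boxtimes\cL_\mu$, and consider
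$$
\Phi(y)=\tr\big((C,y),R\Gamma(Z,\cK\otimes\cL)^{\tG}\big).
$$
Let $Z_B$ be the fibre at $B$ of the first projection $Z\to\cB$, and let $Z_\Sigma$ be the part of $Z$ above $\Sigma$. The action maps from $\tG\times Z_B$ and $\tG\times Z_\Sigma$ to $Z$ are smooth. So the formation of $\cF^\vee$ and $\cK$ commutes with restriction to $Z_B$ and to $Z_\Sigma$.
\smallskip

{\it First computation.} As $Z=\tG\times^BZ_B$, the complex defining $\Phi$ is the $B$-cohomology of $R\Gamma(Z_B,\cK\otimes\cL)$. It is obtained by tensoring with $\Lambda^\bullet\n^+$ and taking $\widetilde T$-invariants.

The scheme $Z_B$ is the zero scheme of the map from ${\sf Y}=\tilde\g$ to $U=\g/\mathfrak b$. We grade by height and take $\Psi=R\Gamma(-\otimes\cL)$. The cohomology of $\Psi\cK'$ is a finite $\mathcal O(\g)$-module supported on $\n$, so it is admissible. Hence the cohomology defining $\Phi$ is finite-dimensional, and $\Phi$ is a Laurent polynomial. By (\ref{trace}),
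$$
\Phi(u^{-1})=\CT\left(\frac{\det(1-t\,|\,\n^+)}{\det(1+ut\,|\,\n)}\ \tr(\dot t,\Psi\Sq_{\sf Y}\cF^\vee)\right),\qquad\dot t=(t,u^{-1}).
$$
For $x\in W_0$, let ${\sf T}_x$ be the cotangent space of $\tilde\g$ at $(0,xB)$, and let ${\sf f}_x$ be the character of the derived fibre of $\cF^\vee$ at this point of ${\sf Y}$. The localization formula \cite{Th}, applied to the convolution product, gives
$$
h_x(s)=\det(1-qs\,|\,\n^+)\,\frac{{\sf f}_x(\dot s)}{\det(1-\dot s\,|\,{\sf T}_x)},\qquad\dot s=(s,q^{-1}).
$$
The fixed points of a generic $\dot t$ are the $(0,xB)$ with $x\in W_0^*$, and $\det(1+\dot t\,|\,{\sf T}_x)=\Delta\,x(\zeta)$. So localization and (\ref{Adams}) give
$$
\tr(\dot t,\Psi\Sq_{\sf Y}\cF^\vee)=g\sum_{x\in W_0^*}\frac{{\sf f}_x(\dot t^{\,2})\,x(f)}{\det(1-\dot t\,|\,{\sf T}_x)}=\frac{\Delta\,g\,\zeta\,\cE(h\otimes f)}{\det(1-qt^2\,|\,\n^+)} .
$$
Collecting the factors, we obtain
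\begin{equation}\label{first}
\Phi(u^{-1})=u^{-N}\Delta\,\CT\big(\kappa\,g\,\cE(h\otimes f)\big).
\end{equation}

{\it Second computation.} Let $\mathcal G$ be the direct image of $\cK\otimes\cL$ on $\g$. It is supported on $\cN$, so its cohomology is filtered by its local cohomology along the nilpotent orbits. For the orbit $i:O\to\g$ of $e$, the local cohomology has an exhaustive filtration whose pieces are the tensor products of $i^!\mathcal G$ with the symmetric powers of the normal bundle. The fibre of $i^!\mathcal G$ at $e$ is $i_e^!(\mathcal G|_\Sigma)$, where $i_e:\{e\}\to\Sigma$. Invariant cohomology on $O$ is cohomology of the stabilizer of $e$. So the contribution of $O$ is computed by the invariants of the reductive centralizer in
\begin{equation}\label{stratum}
\Lambda^\bullet\mathfrak u_e^\vee\otimes{\rm Sym}(\g_{\bar e})\otimes i_e^!(\mathcal G|_\Sigma).
\end{equation}
Here $y=a^{-2}$ acts through $(\varphi(a),a^{-2})$, and all its weights on $\g_{\bar e}$ are positive.

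Let $\tilde\g_\Sigma$ be the inverse image of $\Sigma$ in $\tilde\g$. Then $Z_\Sigma$ is the zero scheme of the difference map from ${\sf Y}=\tilde\g_\Sigma\times\tilde\g_\Sigma$ to $U=\g_{\bar e}$. Take $\Psi=i_e^!Rp_*(-\otimes\cL)$, where $p:{\sf Y}\to\Sigma$ is the first projection. The cohomology of $\Psi\cK'$ is finite-dimensional, since $p$ is proper on $Z_\Sigma$. So (\ref{stratum}) is admissible for the grading by $y$, and $\Phi(y)$ is the sum of the Laurent series contributed by the orbits.

Two orbits exchanged by $C$ contribute $0$, and for them $R_e$ is empty. By (\ref{trace}), a stable orbit contributes
$$
\int_{R_e}\frac{\det(1-\gamma\,|\,\mathfrak u_e^\vee)}{\det(1+\gamma\,|\,U^\vee)}\cdot\frac{\tr(\gamma,\Psi\Sq_{\sf Y}\cF^\vee)}{\det(1-\gamma\,|\,U)}\,dk,\qquad\gamma=(k\varphi(a),a^{-2}).
$$
The series converges for $a>1$, uniformly in $k$, so we may put $a=u^{1/2}$ and $\gamma=\dot t$. The first quotient becomes the density in the proposition.

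By the localization formula, the second quotient is the Lefschetz integral on ${\sf Y}$ of $\ch_{\dot t}(\Sq_{\sf Y}\cF^\vee\otimes\cL)$. The class of $\cF^\vee$ comes from $\widetilde\Sigma\times\widetilde\Sigma$, and the normal bundle of $\widetilde\Sigma$ in $\tilde\g_\Sigma$ is trivial with fibre ${\rm Lie}\,\widetilde T$. Each of its two copies contributes $(1-q)^n/\det(1-uC)=\Delta$. By (\ref{Adams}) and (\ref{xi}), the second quotient is therefore $\Delta^2(h\xi_{t,f}|\xi_{t,g})$. Comparison with (\ref{first}) ends the proof. \fin

\section{The Plancherel formula}

\begin{lemma}\label{Kill} We have $\cE(\mathcal R)=0$.
\end{lemma}

\pf Let $m=\sum_ih^i\otimes f_i$ be one of the generators (R1)--(R3), with $h^i\in\cH_J$. For $h\in\widetilde\cH$ we have
$$
\zeta\,\cE(hm)=\sum_{y\in W_0}h_y(t^2)\,\cE_y,\qquad\cE_y=\sum_{x\in W_0^*}\sum_i(y\,h^i_{y^{-1}x})(t^2)\,x(\zeta f_i).
$$
Now $\cE_y=0$ unless $y\in W_0^*W_J$, and $\cE_{xy}=x(\cE_y)$ for $x\in W_0^*$. The generators (R2) and (R3) change sign under $*$, so for them $\cE_{y^*}=-\cE_y$. It therefore suffices to treat $y=1$ for (R1), and $y=\sigma_\alpha$ for (R2) and (R3).

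Put $z=z^\delta$. Then $\alpha(t^2)$ is $z^2$ in the first case and $z$ in the others. In the third case $t$ acts by $-z$ on the root space of $\delta$. So $\varrho=\sigma_J(\zeta)/\zeta$ equals, respectively,
\begin{equation}\label{rho}
\frac{u+z}{1+uz},\qquad\frac{q-z}{1-qz},\qquad\frac{(q-z)(u-z)}{(1-qz)(1-uz)} .
\end{equation}
In (R1) we have $\sigma_\alpha f=z^{-1}f$. By (\ref{DL}), the three equations $\cE_y=0$ read
$$
z^{-1}{\sf p}(z^2)+{\sf c}(z^2)\varrho=v,\qquad{\sf c}(z^{-1})={\sf c}(z)\varrho,
$$
$$
{\sf c}(z^{-1})\big({\sf p}(z^2)-{\sf p}(z)-v\big)+{\sf c}(z){\sf c}(z^2)\varrho=0 .
$$
Each follows by substituting the corresponding value from (\ref{rho}). \fin

\begin{theorem}\label{Plancherel} For $h\in\widetilde\cH$ and $f,g\in\CC[\Lambda]$,
\begin{align*}
(h\,b(f),b(g))&=\epsilon^{n_+}\CT\big(\kappa\,g\,\cE(h\otimes f)\big)\\
&=u^N(1-u)^n\sum_e\int_{R_e}\frac{\det(1-t^{-1}\,|\,\mathfrak u_e)}{\det(1+ut\,|\,\g_e)}\,(h\xi_{t,f}\,|\,\xi_{t,g})\,dk .
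\end{align*}
\end{theorem}

\pf The second equality is Proposition \ref{Residue}. That proposition also shows that the form
$$
[h\otimes f,h'\otimes g]=\CT\big(\kappa\,g\,\cE(h'^\flat h\otimes f)\big)
$$
on $\cM'$ is symmetric. By Lemma \ref{Kill}, its radical contains $\mathcal R$. By Lemmas \ref{Rel} and \ref{Span}, it remains to compare Lemma \ref{Gram} with
$$
[T_w\otimes z^\mu,z^\nu]=\sum_{x\in W_0^*}\CT\Big(\kappa\ (T_w)_x(t^2)\ \frac{x(\zeta)}{\zeta}\ z^{x\mu+\nu}\Big),\qquad w\in W_0,\ \mu,\nu\in\Lambda^+ .
$$
The first three factors have expansions with exponents $\geq0$, and $x\mu+\nu\geq\nu-\jmath\mu$. So the sum vanishes unless $\nu\leq\jmath\mu$. By symmetry it also vanishes unless $\mu\leq\jmath\nu$. If $\nu=\jmath\mu$, only the $x$ with $x\mu=w_0\mu$ contribute, through the constant terms of the three factors.

The constant term of $\kappa$ is $1$, and that of $x(\zeta)/\zeta$ is $u^{l(x)}$ by (\ref{rho}). Expand $T_w$ along a reduced word by (\ref{DL}). In a term containing a factor ${\sf p}$, the first such factor is evaluated at a positive root, and ${\sf p}(0)=0$. The remaining term is $w$ times a product of $l(w)$ factors ${\sf c}$ evaluated at positive roots, and ${\sf c}(0)=-1$. So the sum is $v^{l(w)}$ if $w\in W_0^*$ and $w\mu=w_0\mu$, and is $0$ otherwise. This agrees with Lemma \ref{Gram}. \fin

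\section{Generalized Poincar\'e series}

Fix a discrete parameter $\phi=(s,e)$. Put $\Lambda_o=\Lambda\cap(\mu_o+Q)$, and let $\CC[\Lambda_o]$ be the span of the $z^\mu$ with $\mu\in\Lambda_o$. Then $\cM_\omega=\cH\,b(\CC[\Lambda_o])$. Let $\Pi$ be the orthogonal projection of $L^2(H\backslash G)^I$ onto the subspace where the centre of $\cH$ acts by evaluation at $s$. We choose lifts to $\tG C$ of the elements of $\cX_\phi$.

\begin{proposition}\label{Atom} Let $h\in\cH$, $f\in\CC[\Lambda_o]$ and $g\in\CC[\jmath\Lambda_o]$. Put $c_H=u^N(1-u)^{n_F}(1+u)^{n-n_F}$. Then
$$
\big\langle h\,\Pi\,b(f),T_{w_0}^{-1}\jmath\,b(g)\big\rangle_H=\frac{c_H}{|A|}\sum_{t\in\cX_\phi}\frac{\det(1-t^{-1}\,|\,\g_e)}{\det(1+ut\,|\,\g_e)}\,(h\xi_{t,f}\,|\,\xi_{t,g}).
$$
\end{proposition}

\pf For these $h,f,g$ the integrands of Theorem \ref{Plancherel} are invariant under the centre of $\tG$, so we may replace $R_e$ by its image in $\hG C$. Multiply $h$ by a variable central element of $\cH$. The left side of the theorem is then given by a spectral measure, and the right side by the images of the $dk$ under $k\mapsto t^2$. Both are complex measures on a compact set of classes $s'$ with $s'$ conjugate to $\bar s'^{-1}$. On such a set the centre is a self-adjoint algebra that separates points. By the Stone--Weierstrass theorem the two measures agree. We compare their masses at $s$.

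A tempered parameter is determined up to conjugacy by its semisimple element. So only the orbit of $e$ contributes, through the conjugacy classes in $R_e$ that correspond to $\cX_\phi/A$. Such an element $k$ has finite centralizer $A_t$. Conjugation therefore covers its class with degree $|A_t|$ and Jacobian $\det(1-k^{-1}|\mathfrak r_e)>0$. The class has measure $\det(1-k^{-1}|\mathfrak r_e)/|A_t|$, and the formula follows. \fin

In particular, the image of $\Pi$ is a finite sum of modules $M_{\phi,\rho}$.

We need the formal degrees, for the Haar measure that gives $I$ volume $1$:
\begin{equation}\label{fd}
\fd(\pi_{\phi,\rho})=q^N(1-q)^n\,\frac{\dim\rho}{|A|}\,\frac{\det(1-s^{-1}\,|\,\g_e)}{\det(1-qs\,|\,\g_e)} .
\end{equation}
This is a known case of the Hiraga--Ichino--Ikeda formula \cite{FOS}. In our normalization it is Proposition \ref{Atom} for the group ${\rm Res}_{E/F}\HH_E$, with $f=g=1$ and the element $h\otimes1$. Indeed, $\cM_1$ is then the bimodule $\cH$ and $b_0=T_{w_0}$, so the left side is $\sum_\rho\fd(\pi_{\phi,\rho})\tr(h|M_{\phi,\rho})$. Identify the dual group with $\hG\times\hG$ so that $C$ exchanges the factors. The parameter $(\phi,\phi)$ has $|A|$ extensions, all conjugate. For one of them the fixed locus is the diagonal of $\cB_e^s\times\cB_e^s$, and (\ref{xi}) becomes $\ell_t(x\otimes x')=(x|x')$. Thus $((h\otimes1)\xi_t|\xi_t)=\tr(h|\bV_\phi)$, which gives (\ref{fd}).

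\begin{theorem}\label{Main} The series (\ref{series}) acts on $\bV_\phi$ by the formula of Theorem \ref{A}.
\end{theorem}

\pf Since $|\Xi(T_w)|\leq q^{l(w)/2}$, the form $\Xi$ extends continuously to the Schwartz algebra of $\cH$ (\cite{Op2}, \S6). As $\|ha_\omega\|^2=\Xi(h^*h)$, with $h^*$ the Hilbert adjoint, so does the map $h\mapsto ha_\omega\in L^2(H\backslash G)$. For a discrete series representation $\pi$ with module $M$, the Schwartz algebra contains the central idempotent
$$
e_\pi=\fd(\pi)\sum_wq^{-l(w)}\tr(T_{w^{-1}}|M)\,T_w .
$$
By continuity, $e_\pi a_\omega$ is the projection of $a_\omega$ to the $M$-isotypic subspace. By (\ref{series}),
\begin{equation}\label{proj}
\langle he_\pi a_\omega,a_\omega\rangle_H=\Xi(he_\pi)=\fd(\pi)\tr(h\bL\,|\,M).
\end{equation}
Take $f=z^{\mu_o}$ and $g=z^{\jmath\mu_o}$ in Proposition \ref{Atom}. Then $b(f)=\jmath\,b(g)=Pa_\omega$, and the left side is
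$$
\sum_\rho\fd(\pi_{\phi,\rho})\tr(hP\bL\check PT_{w_0}^{-1}\,|\,M_{\phi,\rho}).
$$
Insert (\ref{fd}), and use $1-s^{-1}=(1-t^{-1})(1+t^{-1})$ and $1-qs=(1-ut)(1+ut)$. We find that the two sides of Theorem \ref{A} have the same trace against every $h\in\cH$. Both commute with $A$, and $\cH$ maps onto ${\rm End}_A(\bV_\phi)$ by (\ref{KL}). So they are equal. \fin

\section{Multiplicities}

For $t\in\cX_\phi$ and $a\in A_t$, the commutator $ata^{-1}t^{-1}$ of lifts is central in $\tG$. We put $\chi_t(a)=\mu_o(ata^{-1}t^{-1})$. For $f\in\CC[\Lambda_o]$, the classes $\ch_{\dot t}(f)$ and $\xi_{t,f}$ are eigenvectors of $A_t$ with character $\chi_t$. Write $\bV_\phi^{\chi_t}$ for this eigenspace.

\begin{lemma}\label{Onto} The map $h\otimes f\mapsto(h\xi_{t,f})_t$ from $\cH\otimes\CC[\Lambda_o]$ to $\bigoplus_{t\in\cX_\phi/A}\bV_\phi^{\chi_t}$ is surjective.
\end{lemma}

\pf Fix $t$. Let $K_t$ be the identity component of its centralizer in $\hG$, let $A'=A\cap K_t$, and let $\g(t)$ be the $u$-eigenspace of $t$. As $\dot t$ fixes no non-zero vector of $\g_{\bar e}$, the orbit $K_te$ is open in $\g(t)$. We use Chow groups with complex coefficients. By \cite{DLP}, the cycle map identifies that of $\cB_e^s$ with $\bV_\phi$.
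\smallskip

{\it Step 1: orbits.} The map $B'\mapsto(B',tB')$ identifies $\cB^s$ with the fixed locus of $(B',B'')\mapsto(tB'',tB')$. In a homogeneous space, the fixed locus of a semisimple automorphism is a finite union of open orbits of the connected centralizer. So the $B'\in\cB^s$ with a given $w=\pos(B',tB')$ form a finite union of open $K_t$-orbits $O$. Put $l(O)=l(w)$ and $O_e=O\cap\cB_e$. The orbits in the boundary of $O$ are shorter than $O$.

The pairs $(x,B')\in\g(t)\times O$ with $x\in\n_{B'}$ form a vector bundle $V_O$ on $O$. The stabilizer of $B'$ in $K_t$ lies in $B'$, so the $K_t$-equivariant Chow ring of $V_O$ is generated by the $c_1(\cL_\lambda)$. The same is then true of the open subset $K_t\times^{A'}O_e$. Thus $O_e$ is smooth, and $CH(O_e)^{A'}$ is generated by the $c_1(\cL_\lambda)$.
\smallskip

{\it Step 2: generation.} Put $\mathcal T_t=CH(\cB_e^t)^{A'}$, and let $\bV'$ be the $\cH$-submodule generated by its direct image in $\bV_\phi$. We claim that $\bV'=\bV_\phi^{A'}$.

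We show by induction on $l(O)$ that $\bV'$ contains the invariant cycles supported on $O$ and on shorter orbits. The orbits of length $0$ are the components of $\cB^t$, so let $l(O)>0$. The module $\bV'$ is stable under the $c_1(\cL_\lambda)$, which are the logarithms of the unipotent parts of the $Y^\lambda$. By Step 1, it suffices to find in $\bV'$ one such cycle whose restriction to $O_e$ is invertible.

Choose $\alpha$ with $\sigma_\alpha w<w$. Let $\n_{B',\alpha}\subset\n_{B'}$ be the nilradical of the parabolic subalgebra of type $\alpha$, and let $\mathcal D\subset\cB_e^s$ be defined by $e\in\n_{B',\alpha}$. It is a smooth divisor where $s$ acts by $q$ on $\n_{B'}/\n_{B',\alpha}$, and is all of $\cB_e^s$ elsewhere. It contains $O_e$, because $e\in\n_{B'}\cap\n_{tB'}\subset\n_{B',\alpha}$ for $B'\in O_e$. Localize the kernel of $T_\alpha+1$ at $\dot s$. This shows that $T_\alpha+1$ acts through the smooth correspondence of pairs of points of $\mathcal D$ on a common line of type $\alpha$, weighted by an invertible class.

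Consider the line of type $\alpha$ through a point $B'\in O$. There are two cases.

(a) $\sigma_\alpha w\neq w\sigma_{\alpha^*}$. The point $B''$ of the line nearest to $tB'$ is fixed by $s$. Its orbit $O'$ has position $\sigma_\alpha w\sigma_{\alpha^*}$, and the other $s$-fixed points of the line lie in $O$. Suppose that $s$ acts by $q$ on $\n_{B''}/\n_{B'',\alpha}$. Take a root vector $x\in\n_{B''}\setminus\n_{B'',\alpha}$, relative to a $t$-stable maximal torus of $B''\cap tB''$. Then $\Ad(t)x\in\n_{B'',\alpha}$. So $x+u^{-1}\Ad(t)x$ lies in the fibre of $V_{O'}$ but not in $\n_{B'',\alpha}$. Hence $\mathcal D$ is always transverse to $O'_e$.

(b) $\sigma_\alpha w=w\sigma_{\alpha^*}$. Then $t$ followed by projection is an automorphism of the line with square $s$. It exchanges $B'$ with another point, so it is an involution and $s$ acts trivially on the line. Its two fixed points have position $\sigma_\alpha w$, and the other points lie in $O$. Let $O'$ be the orbit of one of the fixed points. Near $O'_e$ we have $\mathcal D=\cB_e^s$.

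In both cases $O'$ is shorter than $O$, and $(T_\alpha+1)[\overline{O'_e}]$ is supported on $O$ and on shorter orbits. Above each point of $O_e$ the correspondence meets $\overline{O'_e}$ transversally in one or two points. These lie in $O'_e$ and on the same component of the correspondence, so their contributions do not cancel. The restriction to $O_e$ is therefore invertible, and the claim is proved.
\smallskip

{\it Step 3: the period vectors.} The character $\chi_t$ is trivial on $A'$. By Step 2, $\bV_\phi^{\chi_t}$ is generated by the direct image of $\mathcal T_t^{\chi_t}=\ch_{\dot t}(z^{\mu_o})\,\mathcal T_t^{A_t}$. By (\ref{xi}), $\xi_{t,f}$ is the direct image of $\beta\,\psi^{-1}\ch_{\dot t}(f)$, for a unit $\beta\in\mathcal T_t^{A_t}$ independent of $f$. So it remains to see that $\CC[\Lambda\cap Q]$ maps onto $\prod_{t\in\cX_\phi/A}\mathcal T_t^{A_t}$.

The $\hG$-conjugacy classes of pairs $(t,B')$, with $t\in\hG C$ semisimple and $tB'=B'$, are the points of the torus ${\rm Spec}\,\CC[\Lambda\cap Q]$. On the component of $\cB^t$ through $B'$, the class $\ch_{\dot t}(f)$ is the Taylor series of $f$ at the corresponding point, evaluated on the $c_1(\cL_\mu)$, $\mu\in\Lambda$. These span all the $c_1(\cL_\lambda)$, since $\cL_\lambda\simeq\cL_{\lambda^*}$ on $\cB^t$. As $K_te$ is dense in $\g(t)$, an element of $\hG$ that conjugates $t$ into $\cX_\phi$ lies in $AK_t$. So two pairs $(t,O)$ with $l(O)=0$ give the same point only if they are $A$-conjugate. We conclude by Step 1 and the Chinese remainder theorem. \fin

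\begin{theorem}\label{Mult} The image of $\Pi$ is isomorphic to $\bigoplus_{t\in\cX_\phi/A}\bV_\phi^{\chi_t}$, and the equalities of Theorem \ref{C} hold.
\end{theorem}

\pf Lemma \ref{Onto} holds equally for $\jmath\Lambda_o$ and the characters $\chi_t^{-1}$. The form $(\,|\,)$ pairs the two eigenspaces perfectly, and the coefficients in Proposition \ref{Atom} are non-zero. So $h\otimes f\mapsto\Pi\,h\,b(f)$ has the same kernel as the map of Lemma \ref{Onto}. This proves the first assertion.

Let $M=M_{\phi,\rho}$. By Frobenius reciprocity and \cite{Bo},
$$
\Hom_H(\pi_{\phi,\rho},\CC)=\Hom_\cH(M,C^\infty(H\backslash G)^I).
$$
Every such homomorphism takes its values in $L^2$. Indeed, up to bounded scalars, the vectors $a_w/\|a_w\|$ have the form $hY^\lambda b_\mu$, with $h$ and $\mu$ in finite sets and $\lambda\in Q$ dominant. By Casselman's criterion, $\check Y^\lambda=T_{w_0}^{-1}Y^{\jmath\lambda}T_{w_0}$ decreases exponentially on $M$. So $\dim\Hom_H(\pi_{\phi,\rho},\CC)$ is the multiplicity of $M$ in the image of $\Pi$. By (\ref{KL}) this is the sum in Theorem \ref{C}.

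Finally, split the $M$-isotypic subspace into orthogonal copies of $M$, and let $x_i\in M$ be the components of $a_\omega$. They are linearly independent, because $a_\omega$ generates $\cM_\omega$. By (\ref{proj}), $\fd(\pi_{\phi,\rho})\,\bL=\sum_ix_i\otimes x_i^*$, where $x_i^*$ is the Hermitian product with $x_i$. So the rank of $\bL$ is the same multiplicity. \fin

The last formula also shows that $\bL$ is positive semi-definite.

\section{Test vectors and examples}

\begin{theorem}\label{Test} Let $\HH$ be quasi-split. Then the sign character of $\cH_0$ occurs once in $M_{\phi,1}$, and the period of a unit vector of this type is given by Theorem \ref{B}.
\end{theorem}

\pf By (\ref{DL}), the $A$-invariant class $1\in\bV_\phi$ and the form $(\,\cdot\,|1)$ transform by the sign character. This character occurs at most once in a simple module, as it occurs once in a principal series. So the period is $(\bL1|1)/(1|1)$. The elements $P$, $\check P$ and $T_{w_0}$ act by $\pm1$ on the sign character.

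We have $R\Gamma(\widetilde\Sigma,\mathcal O)=\mathcal O(\Sigma\cap\cN)$, and $\Sigma\cap\cN$ is the complete intersection in $\Sigma$ defined by the basic invariants. The localization formula gives
$$
(\xi_t|1)=\ell_t(1)=\frac{\prod_i(1-\varepsilon_iu^{d_i})}{\det(1-ut\,|\,\g_e)},\qquad(1|1)=\frac{\prod_i(1-q^{d_i})}{\det(1-qs\,|\,\g_e)} .
$$
By Theorem \ref{Main}, the period is
$$
\pm\frac{u^{-N}}{(u+1)^{n_F}(u-1)^{n-n_F}}\ \prod_i\frac{u^{d_i}-\varepsilon_i}{u^{d_i}+\varepsilon_i}\ \sum_{t\in\cX_\phi}\frac{\det(1+ut\,|\,\g_e)}{\det(1+t^{-1}\,|\,\g_e)} .
$$
The term of $t=k\varphi(u^{1/2})$ equals $\det(k|\g_e)\,u^{2N+n}/\gamma_t$. On the multiplicity space of ${\rm Sym}^j$ in $\g$, the element $k$ is orthogonal for even $j$ and symplectic for odd $j$. Hence $\det(k|\g_e)=\det(k|\g)=\det(C|\g)$, a sign independent of $t$. Since $\bL\geq0$ and $\gamma_t>0$, the overall sign is $+$. \fin

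\noi{\bf Example 1.} Let $\HH$ be split and $e$ regular. Then $\cX_\phi$ has one element $t$, with eigenvalues $\varepsilon_iu^{d_i-1}$ on $\g_e$, and $\varepsilon_i=(-1)^{d_i}$. For the Steinberg representation we get
$$
\bL=\prod_i\frac{1-(-u)^{-d_i}}{(1+u^{-1})\big(1-(-u)^{1-d_i}\big)} .
$$
This is Bott's series at $-1/u$, the value found in \cite{Br1}.
\medskip

\noi{\bf Example 2.} Let $\HH$ be of type $G_2$, $e$ subregular and $s=\varphi(u)$. Then $A=S_3$, and $\cX_\phi$ corresponds to the identity and the three transpositions. The variety $\cB_e^s$ consists of a line and three points. For $\dim\rho=2$, the module $M_{\phi,\rho}$ is the exceptional character of \cite{Br1}, and only the transpositions contribute to it.

For a transposition, $t$ has eigenvalues $u,u,-u,-u^2$ on $\g_e$. At the one of the three points that it fixes, $\dot t$ has eigenvalues $-u^{-1},-u^2$ on the cotangent space of $\widetilde\Sigma$. The element $P\check PT_{w_0}^{-1}$ acts on $M_{\phi,\rho}$ by $-\epsilon^2$. Theorem \ref{Main} gives $\bL=(u^2-u+1)/u$, which is the value of Macdonald's series at $(-1/u,u)$. The other Iwahori-spherical member $\pi_{\phi,1}$ of the packet has multiplicity $2$.
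\medskip

\noi{\bf Example 3.} Keep $\HH$ and $e$, and let $s=a\varphi(u)$ with $a\in S_3$. If $a$ has order $2$, then $\cX_\phi$ is empty and $\bL=0$. If $a$ has order $3$, then $M_{\phi,1}$ has dimension $2$ and $\bL$ has rank $1$. The period of Theorem \ref{Test} is then
$$
\frac{(u-1)(u^6-1)}{u(u+1)(u^2+1)^2} .
$$

\end{document}
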